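\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Intrinsic H\"older estimates for symmetric nonlocal operators]{Intrinsic H\"older estimates for symmetric nonlocal operators: a necessary and sufficient condition}
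\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the symmetric pure jump L\'evy processes for which the theorem of De Giorgi and Nash holds on the intrinsic scale. H\"older and exit time estimates are true for all symmetric, bounded measurable perturbations of the jump measure if and only if the transition density of the L\'evy process overlaps with its typical translates. We assume no isotropy, no positive order, no volume doubling and no boundedness of the heat kernel. The condition holds for every nondegenerate L\'evy measure that is nonincreasing along rays, including singular measures of order zero. An example shows that non-integrability of the kernel alone does not give continuity. The proof uses Fisher information in place of Sobolev inequalities.
\end{abstract}

\maketitle

\section{Introduction}

Heat kernels of elliptic operators in divergence form are continuous, however rough the coefficients are. In the version of Nash \cite{Nas58}, this fact reads as follows.

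\begin{Thm}\label{thm:nash}
Let $q_t$ be the heat kernel of $\sum_{i,j}\partial_i(a_{ij}\partial_j)$, where $(a_{ij})$ is symmetric, measurable, bounded and uniformly positive definite. There are $C,\beta>0$ such that
\[
\int_{\R^d}|q_t(x,z)-q_t(y,z)|\,dz\le C\Big(\frac{|x-y|}{\sqrt t}\Big)^{\beta}.
\]
\end{Thm}

The central step of the proof is an overlap estimate: $q_t(x,\cdot)$ and $q_t(y,\cdot)$ share a fixed portion of their mass when $|x-y|\le\sqrt t$. For Brownian motion this is obvious. The point is that it survives a measurable change of the coefficients.

We determine the jump processes for which the same is true. Let $\nu$ be a symmetric L\'evy measure on $\R^d$, and let $X$ be the L\'evy process with
\[
\E e^{i\xi\cdot X_t}=e^{-t\psi(\xi)},\qquad \psi(\xi)=\int(1-\cos \xi\cdot h)\,\nu(dh).
\]
Given $\kappa\ge1$, we consider Borel functions $a$ on $\R^d\times\R^d$ satisfying
\begin{equation}\label{eq:A}\tag{$A_\kappa$}
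a(x,y)=a(y,x),\qquad \kappa^{-1}\le a(x,y)\le\kappa ,
\end{equation}
and the forms
\begin{equation}\label{eq:form}
\cE^a(f,g)=\frac12\iint\delta_hf(x)\,\delta_hg(x)\,a(x,x+h)\,\nu(dh)\,dx,\qquad \delta_hf=f(\cdot+h)-f .
\end{equation}
We write $\cE$ if $a\equiv1$, and $\cE(f)=\cE(f,f)$. Each $\cE^a$ is a regular Dirichlet form with domain $\cF=\{f\in L^2:\cE(f)<\infty\}$. Its semigroup is denoted by $Q_t$, and that of $X$ by $P_t$.

For $\nu(dh)=|h|^{-d-\alpha}dh$, H\"older estimates are proved in \cite{CK03,Kas09,CCV11}. General scale functions on doubling spaces are treated in \cite{CKW20}, singular measures of order $\alpha$ in \cite{KS14,DK20}, and different orders along the coordinate axes in \cite{ChK20}. Heat kernel bounds for jumps along the axes are obtained in \cite{KKK22}. In all these works the order is positive, and an inequality of Sobolev, Nash or Faber--Krahn type is essential.

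Kassmann and Mimica \cite{KM13,KM17} showed that regularity does not require a positive order, provided that it is measured on a scale intrinsic to the operator. They consider non-divergence operators with kernels comparable to $\ell(|h|)|h|^{-d}$, where $\ell$ may be slowly varying. Their modulus of continuity is a negative power of $L(r)=\int_r^1\ell(s)s^{-1}ds$. As in \cite{BL02}, the proof rests on the fact that a single jump hits any large set with positive probability. Continuity for weakly singular symmetric kernels with a density is studied in \cite{JKW}.

Simple operators lie outside both theories. Take $\psi(\xi)=\sum_{i=1}^d\ln(1+\xi_i^2)$ with $d\ge2$. The heat kernel is unbounded for small times, and $\cF$ embeds into no $L^p$ with $p>2$. At the same time, a single jump reaches only a set of measure zero. Our result covers this operator and those of positive order by one argument, under a condition that is also necessary.

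We assume throughout that $X_t$ has a density $p_t$ for every $t>0$. Without this, even $P_t$ does not map bounded functions to continuous ones. The \emph{intrinsic metric} is $\varrho(x-y)$, where
\begin{equation}\label{eq:rho}
\varrho(x)=\sup_{\xi\ne0}\Big(\frac{1-\cos\xi\cdot x}{\psi(\xi)}\Big)^{1/2}.
\end{equation}
It generates the Euclidean topology. All balls $B_r(x)=\{y:\varrho(x-y)<r\}$ and $B_r=B_r(0)$ refer to this metric. For $0\le u\in L^1$ we call
\[
I(u)=\cE(\sqrt u)\in[0,\infty]
\]
the \emph{Fisher information} of $u$. The exit time from a set $B$ is denoted by $\tau_B$.

\begin{Thm}\label{thm:main}
Let $T_0\in(0,\infty]$. The following statements are equivalent.
\begin{enumerate}
\item[(i)] There are $n\ge1$ and $\eta>0$ such that
\[
\E\int\min\{p_t(y),\,p_t(y+X_{t/n})\}\,dy\ge\eta\qquad(0<t<T_0).
\]
\item[(ii)] There is $N\geq 1$ such that $I(p_t)\le N/t$ for $0<t<T_0$.
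\item[(iii)] For every $\kappa\ge1$ there are $C>0$ and $\beta\in(0,1]$ with the following property. If $a$ satisfies \eqref{eq:A}, then $Q_t$ is the semigroup of a conservative Feller process $(Y_t,\P_x)$ with transition densities $q_t(x,\cdot)$, and for all $x,y\in\R^d$ and $t,r^2\in(0,T_0)$,
\begin{align}
\int|q_t(x,z)-q_t(y,z)|\,dz&\le C\Big(\frac{\varrho(x-y)}{\sqrt t}\Big)^{\beta},\label{eq:holder}\\
\P_x(\tau_{B_r(x)}\le t)&\le C\,\frac{\sqrt t}{r}.\label{eq:exit}
\end{align}
\end{enumerate}
If \textup{(ii)} holds, then $C$ and $\beta$ depend only on $\kappa$ and $N$.
\end{Thm}

\begin{Def}
A bounded Borel function $u$ on $\R^d$ is \emph{harmonic} in an open set $D$ if $u(Y_{t\wedge\tau_B})$ is a martingale under every $\P_x$, whenever $B$ is open with compact closure in $D$.
\end{Def}

\begin{Cor}\label{cor:harm}
Assume \textup{(ii)} and \eqref{eq:A}, and let $r^2<T_0$. If $u$ is harmonic in $B_r(x_0)$, then
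\begin{equation}\label{eq:harm}
|u(x)-u(y)|\le C\|u\|_\infty\Big(\frac{\varrho(x-y)}{r}\Big)^{\beta/2},\qquad x,y\in B_{r/2}(x_0),
\end{equation}
with $C=C(\kappa,N)$. If $T_0=\infty$, bounded functions harmonic in $\R^d$ are constant.
\end{Cor}

Condition (i) involves only the L\'evy process. It is Nash's overlap estimate for constant coefficients, on the scale of the typical displacement. It is therefore implied by any scale invariant pair of continuity and exit estimates, whichever balls are used to state them. For the kernels of \cite{KM13} one has $\varrho(x)^2\asymp1/L(|x|)$ near the origin, so \eqref{eq:harm} gives the same type of modulus as their main theorem. Note, however, that our operators are in divergence form. We prove nothing about the non-divergence operators of \cite{KM13}.

The condition holds for a large class that can be recognized from $\nu$. Following \cite{Kan77}, we call $\nu$ \emph{unimodal} if $\nu=\int U_K\,\Pi(dK)$. Here $\Pi$ is a $\sigma$-finite measure on the compact convex sets $K=-K\neq\{0\}$ of any dimension, and $U_K$ is the uniform distribution on $K$. Mixtures of balls give all radially nonincreasing densities. Mixtures of segments give all symmetric measures with a polar decomposition $k(\theta,r)\,dr\,\sigma(d\theta)$ in which $k(\theta,\cdot)$ is nonincreasing. The measure $\sigma$ is arbitrary, and the order may vanish or vary with the direction and the scale.

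\begin{Thm}\label{thm:uni}
Let $\nu$ be unimodal, and let $\nu(\R^d\setminus V)=\infty$ for every proper linear subspace $V$. Then $X_t$ has a density, and the statements of Theorem \ref{thm:main} hold with $T_0=\infty$ and constants depending only on $d$ and $\kappa$.
\end{Thm}

In this class, regularity thus persists up to the boundary between infinite and finite L\'evy measures, as it does in \cite{KM13}. For general kernels it does not.

\begin{Thm}\label{thm:counter}
For every $\kappa>1$ there are an infinite, absolutely continuous, symmetric L\'evy measure on $\R$, a function $a$ with values in $[1,\kappa]$ satisfying \eqref{eq:A}, and an open set $A$, such that no version of $Q_{1/2}\one_A$ is continuous at the origin.
\end{Thm}

The main step towards Theorem \ref{thm:main} is the stability of the bound in (ii).

\begin{Prop}\label{prop:fisher}
Assume \textup{(ii)} and \eqref{eq:A}. There is $C=C(\kappa,N)$ such that, for every probability density $u$ and $0<t<T_0$,
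\[
\int_t^{2t}I(Q_su)\,ds\le C .
\]
\end{Prop}

For diffusions this follows from Nash's bounds on the entropy of the heat kernel. In our setting the entropy may be infinite, and we argue differently. By an obstacle problem, every density with finite Fisher information has a large part that satisfies a Li--Yau inequality \cite{LY86}, in the square root form of \cite{BHL15}. We show that entropy relative to such a part grows at most linearly in time. A second inequality, for the relative entropy in the opposite order, shows that a fixed fraction of the mass becomes regular on the next larger scale. Since the remaining mass stays under control, the attempt can be repeated.

The functional $I$ is the rate function of Donsker and Varadhan \cite{DV75}. Our second entropy inequality uses their variational bound and is related to the logarithmic estimate in \cite{Nas58}. The passage from Fisher information to displacement is Nash's. The final iteration of oscillations follows \cite{BL02,KM13}.

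Section \ref{sec:levy} contains the facts that concern only the L\'evy process. Section \ref{sec:entropy} proves Proposition \ref{prop:fisher}, and Section \ref{sec:reg} completes the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:harm}. The counterexample is given in Section \ref{sec:counter}. The appendix proves Theorem \ref{thm:uni} and lists examples.

We write $\cP$ for the set of bounded probability densities, and $\Gamma(g)(x)=\int(\delta_hg(x))^2\nu(dh)$. The notation $f\asymp g$ means that $f/g$ is bounded above and below by positive constants.

\section{Translation invariant operators}\label{sec:levy}

\subsection{Fisher information and the intrinsic metric}

The function $(s,s')\mapsto(\sqrt s-\sqrt{s'})^2$ is convex and homogeneous of degree one. Hence, for $c>0$ and every probability measure $\mu$,
\begin{equation}\label{eq:Iprop}
I(cu)=cI(u),\qquad I(u+v)\le I(u)+I(v),\qquad I(\mu*u)\le I(u).
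\end{equation}
In particular $I(P_tu)\le\min\{I(u),I(p_t)\}$ for $u\in\cP$. By Fatou's lemma, $I$ is lower semicontinuous in $L^1$. Plancherel's theorem and \eqref{eq:rho} give
\begin{equation}\label{eq:transl}
\|\delta_xg\|_2^2\le2\varrho(x)^2\,\cE(g),\qquad g\in\cF .
\end{equation}
We will use the Hellinger distance
\[
\Delta_t(x)=2^{-1/2}\|\delta_x\sqrt{p_t}\|_2=\Big(1-\int\sqrt{p_t(y)p_t(y+x)}\,dy\Big)^{1/2}.
\]
It is even, subadditive, continuous and at most $1$, and it tends to $1$ as $|x|\to\infty$.

\begin{Lem}\label{lem:metric}
For $t>0$ and $x\in\R^d$,
\[
\int\Delta_t^2\,d\nu=I(p_t),\qquad \|\delta_xp_t\|_1\le3\Delta_t(x),\qquad \Delta_t(x)^2\le\varrho(x)^2I(p_t).
\]
If $\Delta_t(x)\le\frac13$, then $\varrho(x)^2\le8t$. The metric $\varrho(x-y)$ is finite, generates the Euclidean topology, and has bounded balls.
\end{Lem}

\begin{proof}
The three relations follow from the definition of $I$, the Cauchy--Schwarz inequality and \eqref{eq:transl}. If $\Delta_t(x)\le\frac13$, then $\min\{p_t(y),p_t(y+x)\}$ has integral at least $\frac12$. Integrate the inequality
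\[
1-\cos\xi\cdot x\le2(1-\cos\xi\cdot y)+2(1-\cos\xi\cdot(x+y))
\]
against this function. The result is $\frac12(1-\cos\xi\cdot x)\le4(1-e^{-t\psi(\xi)})\le4t\psi(\xi)$, that is, $\varrho(x)^2\le 8t$.

It follows that $\varrho(x)\to0$ as $x\to0$. Since $1-\cos\theta=\frac12|1-e^{i\theta}|^2$, the function $\varrho$ is subadditive, hence finite and continuous. Finally, $\varrho(x)^2\ge2/\psi(\pi x/|x|^2)$. So $\varrho$ is positive away from $0$ and tends to infinity with $|x|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, \textup{(iii)}$\Rightarrow$\textup{(i)} and \textup{(i)}$\Rightarrow$\textup{(ii)}]
Assume (iii), and take $a\equiv1$ and $r=\eps\sqrt t$ with $\eps<1$. Then
\[
\E\|\delta_{X_{t/n}}p_t\|_1\le C\eps^\beta+2C/(\eps\sqrt n).
\]
This is at most $1$ if we choose first $\eps$ small and then $n$ large. Thus (i) holds with $\eta=\frac12$.

Now assume (i), with $\eta\le\frac12$. Put $s=t/n$ and $g=P_{s/2}\sqrt{p_t}$. Then
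\[
\|g\|_2^2=\langle P_s\sqrt{p_t},\sqrt{p_t}\rangle\ge\eta,\qquad \cE(g)\le\sup\psi e^{-s\psi}\le n/t,\qquad g^2\le p_{t+s/2}.
\]
So $P_{t-s/2}(g^2)$ lies below $p_{2t}$, has mass at least $\eta$, and has Fisher information at most $n/t$. Replacing $t$ by $t/2$, we obtain for every $t<T_0$ a decomposition into nonnegative parts,
\[
p_t=w_t+r_t,\qquad I(w_t)\le2n/t,\qquad\|r_t\|_1\le q:=1-\eta .
\]
The times $t_j=(1-\sqrt q)\,q^{j/2}t$, $j\ge0$, add up to $t$. Therefore
\[
p_t=\sum_{j\ge0}r_{t_0}*\dots*r_{t_{j-1}}*w_{t_j}*p_{t-t_0-\dots-t_j}\quad\text{in }L^1 .
\]
By \eqref{eq:Iprop} and lower semicontinuity, $I(p_t)\le\sum_j2nq^j/t_j\le8n\eta^{-2}/t$.
\end{proof}

\subsection{Densities satisfying a Li--Yau inequality}

For $\lambda>0$, let $\cK_\lambda$ be the set of all $0\le w\in L^1\cap L^\infty$ such that $g=\sqrt w$ belongs to $\cF$ and
\begin{equation}\label{eq:cone}
\cE(g,\phi)\le\lambda\int g\phi\qquad\text{for all }0\le\phi\in\cF .
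\end{equation}
This is the weak form of $\cL\sqrt w\ge-\lambda\sqrt w$, where $\cL$ is the $L^2$-generator of $P_t$. The sets $\cK_\lambda$ increase with $\lambda$ and are invariant under multiplication by positive constants.

\begin{Lem}\label{lem:obstacle}
Let $u\in\cP$, $I(u)<\infty$ and $\lambda>0$. There is $w\in\cK_\lambda$ with $w\le u$ and $\|w\|_1\ge1-I(u)/\lambda$.
\end{Lem}

\begin{proof}
Minimize $J(g)=\cE(g)-\lambda\|g\|_2^2$ over all $g\in\cF$ with $0\le g\le\sqrt u$. A minimizing sequence has bounded energy and is dominated by $\sqrt u$. By \eqref{eq:transl} and the Kolmogorov--Riesz theorem, a subsequence converges in $L^2$. Its limit $g$ is a minimizer. From $J(g)\le J(\sqrt u)$ we get $\|g\|_2^2\ge1-I(u)/\lambda$.

Let $0\le\phi\in\cF$ and $\eps>0$. The competitor $g_\eps=(g-\eps\phi)_+$ satisfies $\cE(g_\eps)\le\cE(g-\eps\phi)$ and $g_\eps^2\ge g^2-2\eps g\phi$. Hence
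\[
0\le J(g_\eps)-J(g)\le-2\eps\,\cE(g,\phi)+\eps^2\cE(\phi)+2\eps\lambda\int g\phi .
\]
Dividing by $\eps$ and letting $\eps\to0$ gives \eqref{eq:cone}. Take $w=g^2$.
\end{proof}

Applying the lemma to squares of test functions, we see that $\bigcup_\lambda(\cK_\lambda\cap\cP)$ is $L^1$-dense in the set of all probability densities.

\begin{Lem}\label{lem:LY}
Let $w_0\in\cK_\lambda$, $t>0$ and $w=P_tw_0$. Then $w\in\cK_\lambda$, $\cL w\in L^1$, $\int\cL w\le0$, and
\begin{equation}\label{eq:LY}
\cL w\ge\Gamma(\sqrt w)-2\lambda w\quad\text{a.e.}
\end{equation}
\end{Lem}

\begin{proof}
For $0\le g\in L^2$, the conditions $g\in\cF$ and \eqref{eq:cone} together are equivalent to
\begin{equation}\label{eq:cone2}
P_sg\ge e^{-\lambda s}g\qquad(s>0).
\end{equation}
Indeed, \eqref{eq:cone} gives $\frac{d}{ds}\langle P_sg,\phi\rangle=-\cE(g,P_s\phi)\ge-\lambda\langle P_sg,\phi\rangle$. Conversely, \eqref{eq:cone2} gives $s^{-1}\langle g-P_sg,\phi\rangle\le\lambda\langle g,\phi\rangle$ for $0\le\phi\in L^2$. The choice $\phi=g$ shows that $g\in\cF$, and $s\to0$ yields \eqref{eq:cone}.

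Let $g_0=\sqrt{w_0}$ and $g=\sqrt w$. Then $g(x)$ is the norm of $z\mapsto g_0(x+z)$ in $L^2(p_t(z)dz)$. By Minkowski's inequality,
\[
P_sg\ge\big(P_t[(P_sg_0)^2]\big)^{1/2}\ge e^{-\lambda s}g .
\]
So $w\in\cK_\lambda$. Moreover $P_sw\ge(P_sg)^2\ge e^{-2\lambda s}w$. The nonnegative functions $(P_sw-e^{-2\lambda s}w)/s$ have integral at most $2\lambda\|w\|_1$, and they converge in $L^2$ to $\cL w+2\lambda w$. Fatou's lemma gives $\cL w\in L^1$ and $\int\cL w\le0$.

Finally, let $0\le\phi\in C_c^\infty$. The identity
\[
\delta_h(g^2)\,\delta_h\phi=2\,\delta_hg\,\delta_h(g\phi)-(\phi+\phi(\cdot+h))(\delta_hg)^2
\]
and \eqref{eq:cone} show that $-\int\phi\,\cL w=2\cE(g,g\phi)-\int\phi\,\Gamma(g)\le\int\phi\,(2\lambda w-\Gamma(g))$.
\end{proof}

\section{Entropy estimates}\label{sec:entropy}

\subsection{Two inequalities for the relative entropy}

In this subsection we assume \eqref{eq:A}, but not (ii). For nonnegative functions $u,w$ let
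\[
H(u|w)=\int\Big(u\ln\frac uw-u+w\Big)\in[0,\infty].
\]
The integrand is nonnegative. Hence, if $\|u\|_1\le 1$ and $0<\eps<1$,
\begin{equation}\label{eq:cheb}
\int u\ln_+\frac uw\le H(u|w)+1,\qquad\int_{\{w<\eps u\}}u\le\frac{H(u|w)+1}{\ln(1/\eps)} .
\end{equation}

\begin{Lem}\label{lem:pair}
Let $u_1,u_2,w_1,w_2>0$, $f_i=u_i/w_i$ and $D=\sqrt{u_2}-\sqrt{u_1}$. Then
\begin{align}
(u_2-u_1)\ln(f_2/f_1)&\ge D^2-2(f_1+f_2)(\sqrt{w_2}-\sqrt{w_1})^2,\label{eq:pair1}\\
(w_2-w_1)(f_2-f_1)&\le\min\{D^2,\ (u_2-u_1)\ln(f_2/f_1)\}.\label{eq:pair2}
\end{align}
\end{Lem}

\begin{proof}
By symmetry we may assume $l:=\frac12\ln(f_2/f_1)\ge0$. Put $b=\sqrt{f_2}\,|\sqrt{w_2}-\sqrt{w_1}|$. The identities
\[
D=\sqrt{f_1}(\sqrt{w_2}-\sqrt{w_1})+\sqrt{u_2}\,(1-e^{-l})=\sqrt{f_2}(\sqrt{w_2}-\sqrt{w_1})+\sqrt{u_1}\,(e^{l}-1)
\]
give $\sqrt{u_2}\,l\ge D-b$ and $\sqrt{u_1}\,l\le D+b$. The left side of \eqref{eq:pair1} equals $2D(\sqrt{u_1}+\sqrt{u_2})\,l$. If $D\ge0$, it is at least $2D(D-b)$. If $D<0$, it is at least $4D\sqrt{u_1}\,l\ge4D(D+b)$. Both bounds are at least $D^2-2b^2$, which proves \eqref{eq:pair1}.

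With $r=f_2/f_1$, the left side of \eqref{eq:pair2} is $u_1(1-r)+u_2(1-1/r)$. Now use $u_1r+u_2/r\ge2\sqrt{u_1u_2}$ for the first bound, and $1-x\le-\ln x$ for the second.
\end{proof}

\begin{Prop}\label{prop:entropy}
Let $u\in\cP$, $w\in\cK_\lambda\cap\cP$ and $t>0$. Then
\begin{align}
H(Q_tu\,|\,P_{2\kappa t}w)+\frac1\kappa\int_0^tI(Q_su)\,ds&\le H(u|w)+4\kappa\lambda t,\label{eq:forward}\\
H(P_{t/\kappa}u\,|\,Q_tu)&\le\kappa t\,I(u).\label{eq:backward}
\end{align}
\end{Prop}

\begin{proof}
Let $(u_t,w_t)$ be either $(Q_tu,P_{2\kappa t}w)$ or $(P_{t/\kappa}u,Q_tu)$. Both components are uniformly bounded and depend continuously on $t\ge0$ in $L^2$. For $t>0$ they are $C^1$ in $L^2$ and belong to $\cF$. For $\eps>0$ put
\[
H_\eps(t)=H(u_t+\eps\,|\,w_t+\eps),\qquad f=\frac{u_t+\eps}{w_t+\eps}.
\]
The integrand of $H_\eps$ is a smooth function of $(u_t,w_t)$ that vanishes to second order at $(0,0)$. Thus $H_\eps$ is continuous on $[0,\infty)$, and for $t>0$
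\begin{equation}\label{eq:Hprime}
H_\eps'(t)=\int\ln f\;\partial_tu_t-\int(f-1)\,\partial_tw_t .
\end{equation}
Here $\ln f$ and $f-1$ belong to $\cF\cap L^\infty$, being Lipschitz functions of $(u_t,w_t)$ that vanish at $(0,0)$. As $\eps\downarrow0$, the integrand of $H_\eps(t)$ increases to that of $H(u_t|w_t)$. Likewise, $|\delta_h\sqrt{v+\eps}|$ increases to $|\delta_h\sqrt v|$ for every $v\ge0$.

In the first case, we apply \eqref{eq:pair1} to the values of $u_t+\eps$ and $w_t+\eps$ at $x$ and $x+h$. The first term in \eqref{eq:Hprime} becomes
\[
-\cE^a(u_t,\ln f)\le-\kappa^{-1}\cE(\sqrt{u_t+\eps})+2\kappa\int f\,\Gamma(\sqrt{w_t}).
\]
By Lemma \ref{lem:LY}, the second term is
\[
-2\kappa\int(f-1)\cL w_t\le-2\kappa\int f\,\cL w_t\le-2\kappa\int f\,\Gamma(\sqrt{w_t})+4\kappa\lambda\int fw_t .
\]
Since $fw_t\le u_t+\min\{w_t,\eps\}$ and $\|u_t\|_1\le1$, we arrive at
\[
H_\eps'(t)+\kappa^{-1}\cE(\sqrt{u_t+\eps})\le4\kappa\lambda\Big(1+\int\min\{w_t,\eps\}\Big).
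\]
Integrating in $t$ and letting $\eps\downarrow0$ proves \eqref{eq:forward}.

In the second case, $H_\eps'=-\kappa^{-1}\cE(u_t,\ln f)+\cE^a(w_t,f-1)$. Write $a=\kappa^{-1}+(a-\kappa^{-1})$, and apply one of the two bounds in \eqref{eq:pair2} to each part:
\[
a\,\delta_hw_t\,\delta_hf\le\kappa^{-1}\,\delta_hu_t\,\delta_h\ln f+\kappa\,(\delta_h\sqrt{u_t})^2 .
\]
Therefore $H_\eps'\le\kappa I(u_t)\le\kappa I(u)$. Since $H_\eps(0)=0$, this proves \eqref{eq:backward}.
\end{proof}

\begin{Lem}\label{lem:moment}
Let $u\in\cP$, and let $\chi\in\cF$ satisfy $\Gamma(\chi)\le\gamma$. Then
\begin{equation}\label{eq:moment}
\Big|\int(Q_tu-u)\chi\Big|\le\kappa\sqrt{2\gamma}\int_0^tI(Q_su)^{1/2}\,ds .
\end{equation}
Moreover, $Q_t$ preserves integrals. In particular $Q_t\cP\subset\cP$.
\end{Lem}

\begin{proof}
Let $v=Q_su$, so that $\frac d{ds}\int v\chi=-\cE^a(v,\chi)$. By the symmetry of $\nu$ and the Cauchy--Schwarz inequality,
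\[
|\cE^a(v,\chi)|\le\kappa\iint\sqrt{v}\;|\delta_h\sqrt v|\,|\delta_h\chi|\,\nu(dh)\,dx\le\kappa\sqrt{2\gamma I(v)} .
\]
This gives \eqref{eq:moment}. If $u\in\cK_\lambda\cap\cP$, the integral on its right side is finite, by \eqref{eq:forward} with $w=u$. Take $\chi=\chi_0(\cdot/R)$, where $\chi_0\in C_c^\infty$ and $\chi_0(0)=1$. Then $\|\Gamma(\chi)\|_\infty\to0$ as $R\to\infty$, so $\int Q_tu=1$. The general case follows by density.
\end{proof}

\subsection{Stability of the Fisher information bound}

From here to the end of Section \ref{sec:reg} we assume (ii) and \eqref{eq:A}. All constants depend only on $\kappa$ and $N$. For $\lambda>0$ and $m\ge2$ let
\[
\cR(\lambda,m)=\{u\in\cP:\ H(u|w)\le m\text{ for some }w\in\cK_\lambda\cap\cP\}.
\]
These sets increase with $\lambda$ and $m$. Their union $\cR$ is dense in the probability densities, and $Q_t\cR\subset\cR$ by \eqref{eq:forward} and Lemma \ref{lem:LY}. One may think of $\cR(\lambda,m)$ as the densities that are regular on the time scale $1/\lambda$, up to an entropy $m$.

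\begin{Lem}\label{lem:step}
There are $c\in(0,\frac12)$ and $M\ge2$ with the following property. If $\lambda>4N/T_0$ and $u\in\cR(\lambda,m)$, then for some $s\le Mm/\lambda$,
\[
Q_su=cu'+(1-c)u'',\qquad u'\in\cR(\lambda/2,2),\quad u''\in\cR(\lambda,Mm).
\]
\end{Lem}

\begin{proof}
Choose $w\in\cK_\lambda\cap\cP$ with $H(u|w)\le m$. By \eqref{eq:forward} with $t=m/\lambda$, there is $s_1\le m/\lambda$ such that $v=Q_{s_1}u$ satisfies $I(v)\le5\kappa^2\lambda$. Put
\[
T=4N/\lambda<T_0,\qquad z=P_Tv,\qquad s=s_1+\kappa T\le(m+4\kappa N)/\lambda .
\]
By (ii), $I(z)\le\lambda/4$. Lemma \ref{lem:obstacle} provides $w'\in\cK_{\lambda/2}$ with $w'\le z$ and $\frac12\le\|w'\|_1\le1$. By \eqref{eq:backward},
\[
H(z\,|\,Q_su)=H(P_Tv\,|\,Q_{\kappa T}v)\le\kappa^2T\,I(v)\le20\kappa^4N .
\]
By \eqref{eq:cheb} there is $\eps=\eps(\kappa,N)\in(0,1)$ such that $E=\{Q_su\ge\eps z\}$ satisfies $\int_{E^c}z\le\frac14$. Hence $\int_Ew'\ge\frac14$.

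Let $u'=w'\one_E/\int_Ew'$ and $c=\eps/4$. Since $u'\le4w'/\|w'\|_1$ and $\ln4<2$, we have $u'\in\cR(\lambda/2,2)$. Also $cu'\le\eps z\one_E\le Q_su$. So $u''=(Q_su-cu')/(1-c)$ belongs to $\cP$, and $u''\le2Q_su$. With $\tilde w=P_{2\kappa s}w\in\cK_\lambda\cap\cP$, the estimates \eqref{eq:cheb} and \eqref{eq:forward} give
\[
H(u''|\tilde w)\le\ln2+2\int Q_su\,\ln_+\frac{Q_su}{\tilde w}\le3+2(m+4\kappa\lambda s).
\]
For a suitable $M$, both this number and $\lambda s$ are at most $Mm$.
\end{proof}

\begin{Lem}\label{lem:half}
There is $\Lambda>0$ such that for $u\in\cR$ and $0<t<T_0$ one can write $Q_tu$ as a finite convex combination
\[
Q_tu=\sum_ic_i\,Q_{t-s_i}u_i+\sum_ic_i'\,u_i',
\]
where $s_i\in[0,t]$, $u_i\in\cR(\Lambda/t,2)$, $u_i'\in\cR$ and $\sum_ic_i'\le\frac12$.
\end{Lem}

\begin{proof}
For $j\ge1$ let $n_j$ be the least integer with $(1-c)^{n_j}\le1/(4j^2)$. Then $M^{n_j}$ grows polynomially in $j$. Put
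\[
\Lambda=4N+8\sum_{j\ge1}2^{-j}M^{n_j},\qquad\lambda_j=2^j\Lambda/t\quad(j\ge0).
\]
Consider a density in $\cR(\lambda_j,m)$ with $j\ge1$. Apply Lemma \ref{lem:step} to it, then to the remainder $u''$, and so on, $n_j$ times in all. The total time needed is at most
\[
(M+\dots+M^{n_j})\,m/\lambda_j\le2M^{n_j}m/\lambda_j .
\]
Each application splits off a piece in $\cR(\lambda_{j-1},2)$. The last remainder belongs to $\cR$ and has weight at most $1/(4j^2)$. We set it aside.

Now let $u\in\cR(\lambda,m)$. Choose $J\ge1$ so large that $\lambda_J\ge\lambda$ and $2M^{n_J}m/\lambda_J\le t/2$. Apply the procedure to $u$ with $j=J$. Apply it with $j=J-1$ and $m=2$ to every piece that was split off, starting at the time when that piece appeared. Continue down to $j=1$.

We are left with finitely many pieces in $\cR(\lambda_0,2)$ and finitely many remainders. Each of them appears no later than
\[
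\frac t2+\sum_{j\ge1}\frac{4M^{n_j}}{\lambda_j}\le t .
\]
The remainders have total weight at most $\sum_j1/(4j^2)<\frac12$. Let all pieces evolve up to time $t$, and recall that $Q_s\cR\subset\cR$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fisher}]
By density, lower semicontinuity and Fatou's lemma, we may assume $u\in\cR$. The times $t_k=\frac13(\frac23)^kt$, $k\ge0$, add up to $t$. Apply Lemma \ref{lem:half} to $u$ with time $t_0$, then to each $u_i'$ with time $t_1$, and so on. The mass that enters round $k$ is at most $2^{-k}$. Hence, for $s\ge t$,
\[
Q_su=\sum_{k\ge0}\sum_ic_{k,i}\,Q_{s-s_{k,i}}u_{k,i}\quad\text{in }L^1,
\]
where $s_{k,i}\in[0,t]$, $u_{k,i}\in\cR(\Lambda/t_k,2)$ and $\sum_ic_{k,i}\le2^{-k}$. By \eqref{eq:Iprop}, lower semicontinuity and \eqref{eq:forward},
\[
\int_t^{2t}I(Q_su)\,ds\le\sum_{k,i}c_{k,i}\int_0^{2t}I(Q_su_{k,i})\,ds\le\sum_{k\ge0}2^{-k}\kappa\big(2+24\kappa\Lambda(\tfrac32)^k\big).
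\]
The last series converges.
\end{proof}

\section{Regularity of heat kernels and harmonic functions}\label{sec:reg}

Condition \eqref{eq:A} is invariant under translations. It therefore suffices to consider balls centered at the origin.

\begin{Lem}\label{lem:tail}
Let $u\in\cP$ vanish outside $B_r$. For $t>0$ and $T,R^2\in(0,T_0)$,
\[
\int\Delta_T\,Q_tu\le C\,\frac{r+\sqrt t}{\sqrt T},\qquad\int_{B_R^c}Q_tu\le C\,\frac{r+\sqrt t}{R}.
\]
\end{Lem}

\begin{proof}
We may assume $t<T_0$. Proposition \ref{prop:fisher} and the Cauchy--Schwarz inequality on dyadic intervals give $\int_0^tI(Q_su)^{1/2}ds\le C\sqrt t$.

The function $\chi=(1-3\Delta_T)_+$ has compact support, and $|\delta_h\chi|\le3\Delta_T(h)$. By Lemma \ref{lem:metric} and (ii), $\Gamma(\chi)\le9N/T$, and hence $\chi\in\cF$. The same lemma gives $1-\chi\le3r\sqrt{N/T}$ on $B_r$. Now Lemma \ref{lem:moment} yields
\[
\int(1-\chi)\,Q_tu\le C(r+\sqrt t)/\sqrt T .
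\]
The first claim follows from $\Delta_T\le1-\chi$. For the second, take $T=R^2/9$. Then $\chi$ vanishes outside $B_R$, by Lemma \ref{lem:metric}.
\end{proof}

The next lemma replaces the hitting estimate of \cite{KM13}. The law $p_T$ takes the role of their measure $\mu_r$.

\begin{Lem}\label{lem:overlap}
There are $A\ge1$ and $c_0\in(0,1)$ such that
\[
\|Q_{Ar^2}(u-v)\|_1\le2(1-c_0)
\]
whenever $Ar^2<T_0$ and $u,v\in\cP$ vanish outside $B_r$.
\end{Lem}

\begin{proof}
Let $A=2+\kappa A_1$, with $A_1$ to be chosen, and $T=A_1r^2$. By Proposition \ref{prop:fisher} there is $s\in[r^2,2r^2]$ with $I(Q_su)+I(Q_sv)\le C/r^2$. Put $\bar u=P_TQ_su$. Lemmas \ref{lem:metric} and \ref{lem:tail} give
\[
\|\bar u-p_T\|_1\le3\int\Delta_T\,Q_su\le C/\sqrt{A_1}.
\]
Fix $A_1$ so that this is at most $\frac18$. By \eqref{eq:backward}, $H(\bar u\,|\,Q_{s+\kappa T}u)\le C\kappa^2A_1$. By \eqref{eq:cheb} there are $\eps=\eps(\kappa,N)\in(0,1)$ and a set $E$ such that
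\[
Q_{s+\kappa T}u\ge\eps\,\bar u\one_E,\qquad\|\bar u\one_E-p_T\|_1\le\tfrac14 .
\]
The same holds for $v$. Consequently $\int\min\{Q_{s+\kappa T}u,Q_{s+\kappa T}v\}\ge\eps/2$. Since $s+\kappa T\le Ar^2$ and $Q_t$ is a contraction in $L^1$, the claim follows with $c_0=\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, \textup{(ii)}$\Rightarrow$\textup{(iii)}]
Let $Q_t$ act on $L^\infty$ by duality, and let $\osc$ denote the essential oscillation. Fix $t<T_0$ and $0\le f\le1$. For a constant $b\ge2$ to be chosen and $k\ge1$, put
\[
r_k=b^{-k}\sqrt{t/A},\qquad s_k=Ar_k^2,\qquad t_k=s_1+\dots+s_k<t,\qquad D_k=B_{r_k}.
\]
Let also $t_0=0$ and $D_0=\R^d$. We claim that
\begin{equation}\label{eq:osc}
\theta_k:=\sup_{s\ge t_k}\,\osc_{D_k}Q_sf\le\vartheta^k,\qquad\vartheta=1-c_0/2 .
\end{equation}
This is clear for $k=0$. Suppose that it holds up to $k-1$. Let $s\ge t_k$, and let $u,v\in\cP$ vanish outside $D_k$. By Lemmas \ref{lem:moment}, \ref{lem:overlap} and \ref{lem:tail}, the function $\sigma=Q_{s_k}(u-v)$ satisfies
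\[
\int\sigma=0,\qquad\|\sigma\|_1\le2(1-c_0),\qquad\int_{D_j^c}|\sigma|\le Cb^{j-k}\quad(1\le j<k),
\]
with $C$ independent of $b$. Subtract a constant from $Q_{s-s_k}f$ to obtain a function $g$ with $|g|\le\theta_{k-1}/2$ on $D_{k-1}$ and $|g|\le\theta_j$ on $D_j$ for $j<k$. Then
\begin{align*}
\int(u-v)\,Q_sf=\int\sigma g&\le(1-c_0)\theta_{k-1}+C\sum_{j=1}^{k-1}b^{j-k}\theta_{j-1}\\
&\le\vartheta^{k-1}\Big(1-c_0+C\sum_{i\ge1}(b\vartheta)^{-i}\Big).
\end{align*}
Choose $b$ so large that the bracket is at most $\vartheta$. Taking the supremum over $u$, $v$ and $s$ proves \eqref{eq:osc}.

Let $\beta=\ln(1/\vartheta)/\ln b\in(0,1]$. It follows that for all $f\in L^\infty$, $x\in\R^d$ and $r>0$,
\[
\osc_{B_r(x)}Q_tf\le C\|f\|_\infty(r/\sqrt t)^\beta .
\]
Let $u_{x,r}$ be the uniform density on $B_r(x)$. By duality, $Q_tu_{x,r}$ converges in $L^1$ as $r\to0$ to a probability density $q_t(x,\cdot)$, and \eqref{eq:holder} holds. For $t\ge T_0$, the limit exists and is continuous in $x$ by the semigroup property. The function $x\mapsto\int q_t(x,y)f(y)\,dy$ is a uniformly continuous version of $Q_tf$. Hence the kernels $q_t$ form a Markov transition function. Lemma \ref{lem:tail} gives
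\begin{equation}\label{eq:tailq}
\int_{B_R(x)^c}q_t(x,y)\,dy\le C\sqrt t/R\qquad(R^2<T_0).
\end{equation}
For $f\in C_c$, the function $Q_tf$ is integrable and uniformly continuous, so it vanishes at infinity. By \eqref{eq:tailq}, $Q_tf\to f$ uniformly as $t\to0$. Thus $Q_t$ is the semigroup of a Feller process $Y$.

Finally, let $\tau=\tau_{B_r(x)}$. On $\{\tau\le t\}$ we have $\varrho(Y_t-x)\ge r/2$ or $\varrho(Y_t-Y_\tau)\ge r/2$. The strong Markov property and \eqref{eq:tailq} give \eqref{eq:exit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:harm}]
Let $x\in B_{r/2}(x_0)$, $\tau=\tau_{B_{r/4}(x)}$ and $t<T_0$. Since $u(x)=\E_xu(Y_{t\wedge\tau})$, we have $|u(x)-Q_tu(x)|\le2\|u\|_\infty\P_x(\tau\le t)$. By \eqref{eq:holder} and \eqref{eq:exit}, for distinct $x,y\in B_{r/2}(x_0)$,
\[
|u(x)-u(y)|\le C\|u\|_\infty\Big(\frac{\sqrt t}r+\Big(\frac{\varrho(x-y)}{\sqrt t}\Big)^\beta\Big).
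\]
The choice $t=r\varrho(x-y)<r^2$ gives \eqref{eq:harm}. For the last assertion, let $r\to\infty$.
\end{proof}

\section{A non-integrable kernel without continuity}\label{sec:counter}

We construct two L\'evy processes that leave the origin through disjoint sets, and we let the coefficient imitate each process on its own set. This scheme is used in \cite{BBCK09} with kernels of two different orders. Here the two L\'evy measures are comparable.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
We may assume $\kappa\le2$. Let $k_0\ge5$ be large. Divide the positive integers into consecutive blocks $J_k$, $k\ge k_0$, of $2\cdot8^k$ elements. Split each block into halves $J_k^+$ and $J_k^-$. Put $m_k=\max J_k$ and $\eps_k=8^{-k}5^{-m_{2k}}$.

Let $\nu_k^\pm$ be $2^k$ times the law of $\zeta5^{-i}+\eps_kU$, where $\zeta\in\{-1,1\}$, $i\in J_k^\pm$ and $U\in[-1,1]$ are independent and uniform. The measures $\nu^\pm=\sum_k\nu_k^\pm$ are carried by disjoint symmetric sets $S^\pm$. Their sum $\nu$ is infinite and absolutely continuous, and $\int|h|\,\nu(dh)<\infty$. L\'evy processes with such measures have densities \cite[Theorem 27.7]{Sat99}.

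Let $A^\pm$ be the set of all numbers that can be written, for some $k\ge k_0$, as
\begin{equation}\label{eq:digits}
x=\sum_{i\le m_{2k}}z_i5^{-i}+e,\qquad z_i\in\{-1,0,1\},\quad|e|<\tfrac13\,5^{-m_{2k}},
\end{equation}
where the first nonzero digit has its index in $J_k$, and $J_{2k}^\pm$ contains more nonzero digits than $J_{2k}^\mp$. These sets are open. In \eqref{eq:digits}, the terms after the $i$-th digit add up to less than $\frac135^{-i}$ in absolute value. Hence $x$ determines its digits successively, and with them $k$. So $A^+\cap A^-=\emptyset$. Define
\[
a(x,y)=\begin{cases}\kappa,&\text{if $x,y\in A^+$, $x-y\in S^+$, or if $x,y\in A^-$, $x-y\in S^-$,}\\1,&\text{otherwise.}\end{cases}
\]

Let $Z$ be the L\'evy process with measure $\kappa\nu^++\nu^-$. It is the sum of its jumps. Let $n_k^\pm(t)$ count the jumps up to time $t$ whose index lies in $J_k^\pm$. These are independent Poisson processes of rates $\kappa2^k$ and $2^k$. Consider the following events.
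\begin{enumerate}
\item Up to time $1$, there are at most $4^k$ jumps with index in $J_k$, and no such index occurs twice.
\item No jump with index in $J_k$ occurs before time $3^{-k}$.
\item $n_{2k}^+(t)>n_{2k}^-(t)$ for all $t\ge3^{-k}$.
\end{enumerate}
The first fails with probability at most $7\cdot2^{-k}$, and the second with probability at most $3(2/3)^k$. By Doob's inequality on dyadic time intervals, the third fails with probability at most $12(\kappa-1)^{-2}(3/4)^k$. For large $k_0$, all three hold for every $k\ge k_0$ with probability at least $\frac34$.

Suppose that they do. Given $t\in(0,1]$, let $J_k$ be the first block that has been used up to time $t$. By (1), $Z_t$ has the form \eqref{eq:digits} with
\[
|e|\le5^{-m_{2k}}\Big(\frac14+\sum_{l\ge k}4^l8^{-l}\Big)<\frac13\,5^{-m_{2k}} .
\]
By (2) we have $t\ge3^{-k}$, and then (3) gives $Z_t\in A^+$. Therefore
\begin{equation}\label{eq:stay}
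\P(Z_t\in A^+\text{ for all }0<t\le1)\ge\tfrac34 .
\end{equation}

On functions $g\in\cF$ vanishing outside $A^+$, the Dirichlet form of $Z$ equals $\cE^a(g,g)+\int Vg^2$, where
\[
V(x)=(\kappa-1)\,\nu^+(\{h:x+h\notin A^+\})\ge0 .
\]
Passing to the part on an open set and adding a killing term both decrease a semigroup \cite[Sections 4.4 and 6.1]{FOT11}. So $Q_t$ dominates the semigroup of $Z$ killed on leaving $A^+$. Since $Z_s$ has a density, the Markov property and \eqref{eq:stay} give
\[
\E\big[Q_{1/2}\one_{A^+}(Z_s)\big]\ge\tfrac34\qquad(0<s<\tfrac12).
\]
The same argument applies to $A^-$ and the process $Z'$ with measure $\nu^++\kappa\nu^-$. As $A^+$ and $A^-$ are disjoint, it gives $\E[Q_{1/2}\one_{A^+}(Z_s')]\le\frac14$. Both $Z_s$ and $Z_s'$ tend to $0$ as $s\to0$. Hence no version of $Q_{1/2}\one_{A^+}$ is continuous at $0$.
\end{proof}

\appendix

\section{Unimodal L\'evy measures and examples}

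We use two known facts about log-concave probability measures on $\R^d$.
\begin{enumerate}
\item They are closed under convolution and weak limits, and those with invertible covariance have log-concave densities \cite{Bor74}.
\item There are $c_d,C_d>0$ such that $g(y)\le C_de^{-c_d|y|}$ for every (upper semicontinuous) log-concave density $g$ with mean zero and identity covariance \cite{KiS16}.
\end{enumerate}
The variation of a log-concave density along a line is twice its supremum on that line. So (2) and a linear change of variables show that a log-concave density $g$ with covariance $\Sigma$ satisfies
\begin{equation}\label{eq:shift}
\|\delta_xg\|_1\le C_d\min\{1,|\Sigma^{-1/2}x|\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:uni}]
Let $\Sigma(K)$ be the covariance of $U_K$, and let $v$ be a point of $K$ of maximal norm. The subset $\frac34v+\frac14K$ of $K$ has $U_K$-measure at least $4^{-d}$, and its points have norm at least $|v|/2$. Since $\nu$ is a L\'evy measure, it follows that $\int\min\{1,\tr\Sigma(K)\}\,\Pi(dK)<\infty$.

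Let $(s_i,K_i)$ be a Poisson point process with intensity $ds\,\Pi(dK)$. Given these points, let $h_i$ be independent with laws $U_{K_i}$. Put
\[
\Sigma_t=\sum_{s_i\le t}\Sigma(K_i),\qquad X_t=\sum_{s_i\le t}h_i .
\]
The first series converges almost surely, so the second converges conditionally in $L^2$. By the exponential formula, $X$ is the L\'evy process with exponent $\psi$. Given the points, the law of $X_t$ is log-concave with covariance $\Sigma_t$.

The matrix $\Sigma_t$ is almost surely invertible. To see this, divide $[0,t]$ into $d$ intervals. If the range $V$ of the matrix at the start of an interval is a proper subspace, then $\Pi(K\not\subset V)\ge\nu(\R^d\setminus V)=\infty$. So the rank increases during that interval. We conclude that $X_t$ has a conditional density $g$, and $p_t=\E g$.

Let $n$ be an integer. Let $X'$ and $\Sigma'$ be the increments of $X$ and $\Sigma$ over $(t,t+t/n]$. The increments of $\Sigma$ over $n+1$ consecutive intervals of length $t/n$ are exchangeable, so
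\[
\E\tr\big((\Sigma_t+\Sigma')^{-1}\Sigma'\big)=\frac d{n+1}.
\]
If $\mu_1,\dots,\mu_d\ge0$ are the eigenvalues of $\Sigma_t^{-1}\Sigma'$, this trace equals $\sum\mu_i/(1+\mu_i)\ge\frac12\min\{1,\sum\mu_i\}$. Note that $X'$ is independent of $g$ and has conditional covariance $\Sigma'$. By \eqref{eq:shift} and Jensen's inequality,
\[
\E\|\delta_{X'}p_t\|_1\le\E\|\delta_{X'}g\|_1\le C_d\big(\E\min\{1,\tr(\Sigma_t^{-1}\Sigma')\}\big)^{1/2}\le C_d\sqrt{\frac{2d}{n+1}} .
\]
For $n=n(d)$ this is at most $1$. Thus (i) holds for all $t>0$ with $\eta=\frac12$.
\end{proof}

We record three further sources of examples.

\begin{enumerate}
\item Suppose that $p_t$ is bounded and $p_t(0)\le Dp_{3t}(0)$ for $t<T_0$. Then (i) holds with $n=1$ and $\eta=1/D$, because $\min\{p_t(y),p_t(y+x)\}\ge p_t(y)p_t(y+x)/p_t(0)$. This covers every $\nu$ with $\psi(\xi)\asymp|\xi|^\alpha$, including atomic ones.

\item By \eqref{eq:Iprop}, the sum of two L\'evy measures satisfying (ii) again satisfies (ii). If $T_0<\infty$, one may also add any finite symmetric measure.

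\item Let $\nu(dh)=\ell(|h|)|h|^{-d}\one_{\{|h|<1\}}dh$. Assume that $\ell$ varies regularly at zero with index in $(-2,0]$, that it is bounded above and below away from zero, and that $L(0+)=\infty$. By Potter's bounds the density is comparable to a radially nonincreasing one. The ratio can be absorbed into $a$, so Theorem \ref{thm:uni} applies. By \cite[Proposition 2.1]{KM13}, $\psi(\xi)\asymp L(1/|\xi|)$ for $|\xi|\ge5$, while $\psi(\xi)\asymp|\xi|^2$ for $|\xi|\le5$. Since $s^2L(s)$ is almost increasing near zero, \eqref{eq:rho} gives $\varrho(x)^2\asymp1/L(|x|)$ for small $|x|$.
\end{enumerate}

Table \ref{tab} lists some unimodal examples. In No.\ 3--5 (with $d\ge2$, and $\sigma$ singular in No.\ 3), the L\'evy measure is singular and the heat kernel is unbounded for small times.

\begin{table}[ht]
\caption{Exponents and intrinsic metrics near the origin. Here $0<\alpha<2$, and $\sigma$ is a finite measure on the sphere whose support spans $\R^d$.}\label{tab}
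\renewcommand{\arraystretch}{1.5}
\begin{tabular}{ccc}
\toprule
No. & $\psi(\xi)$ & $\varrho(x)^2\asymp$\\
\midrule
1 & $\int|\xi\cdot\theta|^\alpha\,\sigma(d\theta)$ & $|x|^\alpha$\\
2 & $\ln(1+|\xi|^\alpha)$ & $1/\ln(1/|x|)$\\
3 & $\int\ln(1+(\xi\cdot\theta)^2)\,\sigma(d\theta)$ & $1/\ln(1/|x|)$\\
4 & $\ln(1+\xi_1^2)+|\xi_2|^\alpha$ & $1/\ln(1/|x_1|)+|x_2|^\alpha$\\
5 & $\ln(1+\ln(1+\xi_1^2))+\ln(1+\xi_2^2)$ & $1/\ln\ln(1/|x_1|)+1/\ln(1/|x_2|)$\\
\bottomrule
\end{tabular}
\end{table}

\end{document}
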